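# The Optimal Competitive Ratio of Online Sorting in Linear Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online sorting, $n$ reals arrive one by one and are placed irrevocably in an array, so as to minimize the sum of the differences between consecutive entries. With $(1+\varepsilon)n$ cells, the best known deterministic lower bound was $\Omega(\log n/\log\log n)$. We show that the optimal deterministic competitive ratio is $\Theta(\varepsilon^{-1}\log^2 n)$ if the range of the input is known, and $\Theta(\varepsilon^{-1}\log^3 n)$ if it is not. More generally, we determine the ratio up to a constant factor for every array size from $n$ to $O(n)$, both on the line and for general metrics.

## 1. Introduction

An algorithm has an array of $n+s$ cells and receives $n$ reals online. It must put each item in an empty cell on arrival, and may never move it. Its *cost* is the sum of the distances between consecutive items, ignoring empty cells. The offline optimum $\mathrm{OPT}$ is the largest item minus the smallest.

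In the *known-range* model, the items lie in $[0,1]$ and include $0$ and $1$. In the *unknown-range* model they are arbitrary. *Online metric TSP* is the same problem in an arbitrary metric space, with the value $\mathrm{OPT}$ either given or not.

### Previous results

Aamand, Abrahamsen, Beretta and Kleist [2] introduced the problem. For $s=0$ the ratio is $\Theta(\sqrt n)$ [2, 3], and Bertram [7] extended this to general metrics.

For $s=\varepsilon n$, the paper [2] proved a lower bound of $\Omega(\log n/\log\log n)$ and a subpolynomial upper bound. The upper bound was improved by Nirjhor and Wein [11] and by Azar, Panigrahi and Vardi [5]. The latter obtained $O(\varepsilon^{-1}\log^2n)$ for known range and $O(\varepsilon^{-1}\log^3n)$ for unknown range. Both bounds were extended to general metrics by Aamand, Abrahamsen, Bartlmae, Khan, Kleist and Tóth [1], and independently in [6].

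For constant $\varepsilon$, the lower bound has remained $\Omega(\log n/\log\log n)$ in both models; see [6] and the recent account in [4]. Closing the gap is posed as an open problem in [7]. The authors of [6] also ask whether $n^{1-\delta}$ spare cells suffice for a polylogarithmic ratio.

### Our result

**Theorem.** *Fix $\gamma\ge1$, and let $n\ge 2$ and $0\le s\le\gamma n$. The optimal deterministic competitive ratio of online sorting with $n+s$ cells is*
$$
\Theta\!\left(\frac{n}{s+\sqrt n}\,\log^{p}\Big(2+\frac{s^2}{n}\Big)\right),
\qquad
p=\begin{cases}2&\text{for known range,}\\ 3&\text{for unknown range.}\end{cases}
$$
*The same holds for online metric TSP, with $p=2$ if $\mathrm{OPT}$ is given and $p=3$ otherwise. The implied constants depend only on $\gamma$.*

The new consequences are as follows.

- The algorithms of [1, 5, 6] are optimal for $n^{-0.49}\le\varepsilon\le1$, including their dependence on $\varepsilon$.
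- In that regime, not knowing the range costs a factor $\Theta(\log n)$.
- A polylogarithmic ratio requires $n/\mathrm{polylog}\,n$ spare cells. This answers the question of [6] negatively.
- For $s=n^{1/2+o(1)}$ the earlier algorithms can be improved. For example, $s=\sqrt n\log n$ already gives ratio $o(\sqrt n)$.

We do not settle randomized algorithms or arrays of superlinear size.

### Method

The algorithm of [1] (see also [6]) builds trees over the array and labels each node with the first point placed below it. An empty cell is then reserved for points near the label of its lowest labelled ancestor.

We impose this labelling on an *arbitrary* algorithm, and use the labels to forecast the value that each empty cell will receive. If the algorithm has low cost, the forecast can change only a little (Section 3). If it keeps few cells waiting, an adversary can force the forecast to change a lot (Section 2). Sections 4 and 5 deduce the lower bounds, and Section 6 gives the algorithm.

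The adversary's nested epochs are inspired by lower bounds for list labelling [8, 9]. Section 3 uses an elementary form of the principle that a short curve is nearly straight at most scales [10].

Logarithms are base 2. The letter $C$ denotes absolute constants, and $C_q$ denotes constants depending only on $q$.

## 2. A game on measures

Fix an integer $D\ge1$ and radii $r_j=32^{D-j}$ for $0\le j\le D$. The *tent* with centre $y$ and radius $r$ is $\Lambda_{y,r}(x)=\max\{0,1-|x-y|/r\}$. For a finite signed measure $\Delta$ on $\mathbb R$, put
$$
\|\Delta\|=\sum_{j=0}^{D}\min\Big\{r_j,\ \sup_y\Big|\int\Lambda_{y,r_j}\,d\Delta\Big|\Big\}.
$$
This quantity is subadditive and at most $2r_0$. A unit point mass has $\|\delta_x\|=D+1$.

Consider the following game on an interval $J$. In step $\tau=1,\dots,N$, the adversary sees a finite nonnegative measure $\mu_{\tau-1}$ on $\mathbb R$ and chooses $x_\tau\in J$. The opponent answers with any finite nonnegative measure $\mu_\tau$. Let
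$$\Delta_\tau=\mu_\tau-\mu_{\tau-1}+\delta_{x_\tau}.$$
Thus $\Delta_\tau=0$ means that the opponent just removed a unit of mass at $x_\tau$.

**Lemma 1.** *Suppose $|J|=96W/D\ge2r_0$ and $N\ge100r_0$. The adversary has a strategy such that, if every $\mu_\tau$ has mass at most $W$, then $\sum_\tau\|\Delta_\tau\|\ge ND/4000$.*

**Proof.** For the current measure $\mu$, call $f(y,r)=r^{-1}\int\Lambda_{y,r}\,d\mu$ the *density* of a tent.

The interval $J$ contains at least $|J|/(4r_0)$ non-overlapping intervals of length $2r_0$. So some tent of radius $r_0$ supported in $J$ satisfies
$$f(y,r_0)\le 4W/|J|=D/24. \tag{1}$$

Given a tent $\Lambda_{y,r}$, let $y_i=y+ir/32$ and $h_i=\Lambda_{y,r}(y_i)$ for $|i|<32$. Then $\Lambda_{y,r}=\sum_ih_i\Lambda_{y_i,r/32}$, so
$$f(y,r)=\sum_i\frac{h_i}{32}\,f(y_i,r/32).$$
We have $\sum_i h_i/32=1$ and $\sum_i h_i^2/32\ge2/3$. Hence some $i$ satisfies
$$f(y_i,r/32)\le f(y,r)+h_i-\tfrac23. \tag{2}$$

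*The strategy.* At each level $j=0,\dots,D$, the steps are divided into *epochs*. Each epoch has one tent of radius $r_j$. A level-$j$ epoch with tent $\Lambda$ ends after a step if one of the following holds:

- **(E1)** it has lasted $r_j$ steps;
- **(E2)** the sum of $|\int\Lambda\,d\Delta_\tau|$ over its steps exceeds $r_j/48$;
- **(E3)** the current level-$(j-1)$ epoch ends, or the game ends.

Before each step, the adversary starts new epochs where needed, in order of increasing $j$. At level $0$ it chooses a tent by (1). At level $j+1$ it applies (2) to the current level-$j$ tent and the current measure. It then plays the centre of the level-$D$ tent. The supports are nested, so $x_\tau$ lies in all of them.

*Density drops from level to level.* Let $F_j(\tau)\ge0$ be the density of the level-$j$ tent of step $\tau$, measured at the start of its epoch. By (1),
$$\sum_{\tau}\sum_{j<D}\big(F_j(\tau)-F_{j+1}(\tau)\big)\le ND/24. \tag{3}$$

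Fix an epoch of level $j<D$, with tent $\Lambda$ and radius $r$. Let $u_k\in[0,1]$ be the value of $\Lambda$ at the $k$-th point played in the epoch, and let $S_k=u_1+\dots+u_k$.

The $k$-th step lies in a level-$(j+1)$ epoch that began at some step $k'$ with $k-r/32<k'\le k$. Condition (E2) had not occurred before step $k'$. So the density of $\Lambda$ just before that step was at most
$$F_j-\frac{S_{k'-1}}r+\frac1{48}\ \le\ F_j-\frac{S_k}r+\frac1{32}+\frac1{48}.$$
The $k$-th point is within $r/32$ of the chosen centre $y_i$, so $h_i\le u_k+1/32$. Now (2) gives, at the $k$-th step,
$$F_j-F_{j+1}\ge \frac{S_k}{r}-u_k+\frac7{12}. \tag{4}$$
The right side is always at least $-5/12$.

Call the epoch *full* if it lasts $r$ steps, and *short* otherwise. In a full epoch, $\sum_kS_k\ge\sum_ku_kS_k\ge S_r^2/2$. With $\theta=S_r/r$, the average of (4) over a full epoch is therefore at least
$$\theta^2/2-\theta+7/12\ge1/12.$$

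Let $U$ be the total length of the short epochs at levels $j<D$. By (3), $(ND-U)/12-5U/12\le ND/24$. Hence
$$U\ge ND/12.$$

*Charging the short epochs.* When a short epoch ends, charge its length to the epoch of smallest level $j$ that ends at the same step. There are three cases.

- That epoch ends by (E1). It is full, so it is charged at most $\sum_{l>j}r_l\le r_j/31$. Level $j$ has at most $N/r_j$ full epochs, so these charges total at most $ND/31$.
- It ends by (E2). It is charged at most $2r_j$, and its steps contribute more than $r_j/48$ to the $j$-th terms of $\sum_\tau\|\Delta_\tau\|$. These charges total at most $96\sum_\tau\|\Delta_\tau\|$.
- The game ends. This accounts for at most $2r_0\le ND/50$.

Thus $96\sum_\tau\|\Delta_\tau\|\ge(\frac1{12}-\frac1{31}-\frac1{50})ND$, which proves the lemma. ∎

## 3. Forecasting the empty cells

Let $q=32^\lambda$ and $M=q^H$, for integers $\lambda,H\ge2$. Set $D=\lambda H$, so that $r_0=M$.

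Cut the array into segments of $M$ cells, padding the last with dummy cells that are never used. View each segment as a complete $q$-ary *tree* of height $H$. A node of height $h$ is a *block* of $q^h$ cells.

We identify cells with consecutive closed unit intervals, and an item sits at the midpoint of its cell. A block $B$ is then a closed interval of length $|B|$. The *internal cost* of a tree is the cost of the items in it. The internal costs sum to at most the cost of the array, and insertions never decrease any of these costs.

**Labels.** A block $B$ is *opened* when it receives its first item. Its label is that item's position $p_B$ and value $y_B$. Blocks opened by the same item are processed from the top down.

Each opened block gets a slope $\sigma_B$. Roots and leaves have slope $0$. For any other block $B$, with parent $P$:

- if $|p_B-p_P|\ge|B|$, then $B$ is *measured* and $\sigma_B=(y_B-y_P)/(p_B-p_P)$;
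- otherwise $B$ *inherits*, and $\sigma_B=\sigma_P$.

At most three children of any block inherit. Put $\varphi_B(u)=y_B+\sigma_B(u-p_B)$.

**The forecast.** Consider any sequence of insertions into a collection of initially empty trees. For each empty cell of an opened tree, take the smallest opened block $B$ containing it, and push Lebesgue measure on the cell forward by $\varphi_B$. Let $\mu$ be the sum of these measures.

The measure $\mu$ depends only on the past. Its mass is the number of empty cells in opened trees. Define $\Delta_\tau$ as in Section 2, with $x_\tau$ the inserted value.

**Lemma 2.** *Suppose that, at the end, the opened trees have $m$ cells and total internal cost $V$. Then*
$$\sum_\tau\|\Delta_\tau\|\le C\,mH+C_q\,(m+V).$$

It is essential that the first constant does not depend on $q$.

**Proof.** Write $\mathcal E$ for any quantity bounded by $C_q(m+V)$. All blocks below belong to opened trees.

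Applied to a filled cell, the rule defining $\mu$ would give a point mass at the cell's value, since leaves have slope $0$. Hence $\Delta_\tau$ is the sum, over the blocks $B$ opened in step $\tau$, of
$$\Delta_B=(\varphi_B)_*\mathrm{Leb}|_B-(\varphi_P)_*\mathrm{Leb}|_B .$$
Here $P$ is the parent of $B$, and the second term is absent for roots. It suffices to bound $\sum_B\|\Delta_B\|$. Each root contributes at most $2r_0=2M$, so the roots contribute at most $2m$ in total.

On each tree, let $g$ be the piecewise linear interpolation of its final contents, constant beyond its outermost items. The total variation of $g$ over all trees is $V$, and $g(p_B)=y_B$. For every block put
$$\operatorname{osc}(B)=\max_B g-\min_B g,\qquad t_B=1+\operatorname{osc}(B)/|B|.$$
Call a block $G$ *regular* if its height is at least $2$ and each of its $q^2$ grandchildren $B$ satisfies $|t_B/t_G-1|\le q^{-2}$.

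**Step 1: irregular blocks are paid for by the cost.** We show that
$$\sum_{G\text{ irregular}}|G|\sqrt{t_G}\le\mathcal E. \tag{5}$$

Let $L_h=\sum|B|t_B$ and $\Psi_h=\sum|B|\sqrt{t_B}$, where both sums run over the blocks of height $h$. Then $0\le\Psi_h\le L_h\le m+V$. This disposes of heights $0$ and $1$.

Let $G$ have height $h\ge2$, and let $\xi=t_B/t_G$ for a uniformly random grandchild $B$. Oscillation is subadditive over adjacent closed intervals, so $\mathbb E\xi\ge1$. Also $\mathbb E(\sqrt\xi-1)^2=(\mathbb E\xi-1)+2(1-\mathbb E\sqrt\xi)$. Since $t_G\ge1$, it follows that
$$|G|\sqrt{t_G}\;\mathbb E(\sqrt\xi-1)^2\le|G|t_G(\mathbb E\xi-1)+2|G|\sqrt{t_G}\,(1-\mathbb E\sqrt\xi).$$

Summed over the blocks of height $h$, the right side equals $(L_{h-2}-L_h)+2(\Psi_h-\Psi_{h-2})$. The sum over $h$ telescopes to at most $6(m+V)$.

If $G$ is irregular, some grandchild has $|\sqrt\xi-1|\ge1/(3q^2)$. Then $\mathbb E(\sqrt\xi-1)^2\ge1/(9q^6)$. This proves (5).

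**Step 2: $g$ is nearly affine on a regular block.** Let $G=[0,\ell]$ be regular. Put $t=t_G$, $\alpha=t-1$ and $e=10t\ell/q^2$.

Every grandchild has oscillation at most $(\alpha+t/q^2)\ell/q^2$. The interval between $u,v\in G$ is covered by at most $q^2|u-v|/\ell+2$ grandchildren. Hence
$$|g(u)-g(v)|\le(\alpha+t/q^2)\big(|u-v|+2\ell/q^2\big)\le\alpha|u-v|+e/2. \tag{6}$$

Let $g$ attain its minimum on $G$ at $u_-$ and its maximum at $u_+$. By symmetry assume $u_-\le u_+$. Since $g(u_+)-g(u_-)=\alpha\ell$, inequality (6) gives $\alpha u_-\le e/2$ and $\alpha(\ell-u_+)\le e/2$. Applying (6) to the pairs $(u,u_-)$ and $(u,u_+)$ now yields $|g(u)-g(u_-)-\alpha u|\le e$ for all $u\in G$.

So on $G$, the function $g$ is within $e$ of an affine function $\psi$ with $|\psi'|=t_G-1$.

For an opened block write $a_B=1+|\sigma_B|$. Let $P$ be a child of the regular block $G$. Since $2e/|P|=20t_G/q\le t_G/2$, we get
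$$|t_P-t_G|\le t_G/2. \tag{7}$$

Call $P$ *reliable* if it is measured and its parent $G$ is regular. In that case $|\sigma_P-\psi'|\le2e/|P|$. Therefore
$$|a_P-t_G|\le t_G/2,\qquad \sup_P|\varphi_P-g|\le4e\le80\,t_P|P|/q. \tag{8}$$

**Step 3: the slopes have the right magnitude on average.** Let $\kappa_P=0$ if $P$ is regular, and $\kappa_P=\log(qt_P)$ otherwise. By (5), $\sum_P|P|\kappa_P\le\mathcal E$. For opened $B$, let $\omega_B=|\log(a_B/t_B)|$.

Every opened block $B$ with parent $P$ satisfies
$$|\log(t_B/t_P)|\le1+\kappa_P,\qquad |\log(a_B/t_P)|\le1+\kappa_P+\mathbf 1[B\text{ inherits}]\,\omega_P. \tag{9}$$
If $B$ inherits, the second bound holds because $a_B=a_P$. For regular $P$, the remaining claims follow from (7) and (8). For irregular $P$, they follow from $1\le t_B\le qt_P$ and, when $B$ does not inherit, $1\le a_B\le qt_P$. This last case covers leaves, whose parents are irregular by definition.

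Let $Z=\sum_{B\text{ opened}}|B|\omega_B$. A root has $\omega_B=\log t_B\le t_B$, so the roots contribute at most $m+V$. For any other block, $\omega_B$ is at most the sum of the two bounds in (9). Thus $Z\le2mH+\mathcal E+(3/q)Z$, and so
$$Z\le CmH+\mathcal E. \tag{10}$$

**Step 4: the effect of one opening.** Let $B$ be opened, with parent $P$. Put $d=\sup_B|\varphi_B-\varphi_P|$ and $a=\min\{a_B,a_P\}$. The term of radius $r$ in $\|\Delta_B\|$ is at most
$$\min\{2r/a,\ |B|,\ |B|d/r\}.$$
The first bound holds because the term is at most $r$, and because $\int\Lambda_{y,r}(\varphi(u))\,du\le r/|\varphi'|$ for nonconstant affine $\varphi$. The other two hold because a tent takes values in $[0,1]$ and is $1/r$-Lipschitz.

The radii $r\le a|B|$ contribute a geometric series, and so do the radii $r\ge d$. Each remaining radius contributes at most $|B|$. Hence
$$\|\Delta_B\|\le C|B|\log\Big(2+\frac{d}{a|B|}\Big). \tag{11}$$

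We have $d\le|g(p_B)-\varphi_P(p_B)|+(a_B+a_P)|B|$. The first summand is always at most $\operatorname{osc}(P)+|\sigma_P||P|\le q(t_P+a_P)|B|$. If $P$ is reliable, it is at most $80t_P|B|$ by (8). So
$$d\le K_P\,(t_P+a_P+a_B)\,|B|,$$
where $K_P=80$ if $P$ is reliable and $K_P=q+1$ otherwise.

By (9), the ratio of any two of $t_P,a_P,a_B$ is at most $2^{1+\kappa_P+2\omega_P}$. So (11) gives
$$\|\Delta_B\|\le C|B|\,(\log K_P+\kappa_P+\omega_P). \tag{12}$$

An opened non-leaf block that is not reliable is a root, or inherits, or has an irregular parent. By (5), such blocks have total length at most $m+3mH/q+\mathcal E$. Summing (12) and using (10), we obtain
$$\sum_B\|\Delta_B\|\le CmH\Big(1+\frac{\log(q+1)}q\Big)+\mathcal E\le CmH+\mathcal E. \qquad\blacksquare$$

## 4. One phase of the adversary

Put $\eta=1/32000$. During a phase, call a tree *new* if it was empty when the phase began and is now nonempty.

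**Proposition 3.** *For every $A\ge1$ there are $q$, $H_0$ and $c>0$ with the following property. Let $H\ge H_0$, $M=q^H$ and $M^2\le W\le AN$, and let $I$ be an interval of positive length. Against any deterministic algorithm, from any state with at least $N$ items still to come, an adversary can present at most $N$ items from $I$ so that one of the following holds:*

- **(a)** *the new trees contain more than $W$ empty cells;*
- **(b)** *more than $\eta N$ of these items went into trees that were nonempty before the phase;*
- **(c)** *the new trees have total internal cost at least $c\,|I|\,NH^2/W$.*

**Proof.** Rescale the values so that $I$ has length $96W/D$. This length is at least $2M=2r_0$, because $W\ge M^2$ and $D\le M$. If $H_0$ is large, then also $N\ge M^2/A\ge100r_0$.

Play the strategy of Lemma 1 against the forecast $\mu$ of the new trees, and stop as soon as (a) holds. Suppose that all $N$ steps are played and that (a) and (b) both fail. Then every $\mu_\tau$ has mass at most $W$, and the new trees have $m\le N+W\le(A+1)N$ cells.

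An item placed outside the new trees leaves $\mu$ unchanged, so its step has $\|\Delta_\tau\|=D+1$. Let $V$ be the rescaled internal cost of the new trees. Lemmas 1 and 2, with $H=D/\lambda$, give
$$\frac{ND}{4000}\le\eta N(D+1)+\frac{C(A+1)}{\lambda}ND+C_q(A+1)N+C_qV.$$

The first term on the right is at most $ND/16000$. Choose $\lambda$, and hence $q$, so that the second is too. Then choose $H_0$ so that the third is too. It follows that $V\ge ND/(16000\,C_q)$.

Undoing the scaling multiplies $V$ by $|I|D/(96W)$. Since $D\ge H$, this gives (c). ∎

## 5. The lower bounds

Put $\varepsilon=s/n$ and $z=s^2/n$. It suffices to treat $z\ge z_0$ for a large constant $z_0=z_0(\gamma)$. Indeed, extra cells can only help the algorithm, so the bound at $s=\lceil\sqrt{z_0n}\rceil$ gives $\Omega(\sqrt n)$ for all smaller $s$. Bounded $n$ is trivial.

Take $q$ and $c$ from Proposition 3 with $A=80\gamma$. Let $H$ be maximal with $M=q^H\le z^{1/8}$. Since $z\le\gamma^2n$, for large $z_0$ we have
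$$H=\Theta(\log z),\qquad H\ge H_0,\qquad M^2\le\sqrt n\le s .$$

As in [2], the adversary punishes an algorithm that leaves too many gaps by repeating an extreme value.

**Lemma 4.** *Suppose that the items so far are not all equal, and that the nonempty trees contain more than $8s$ empty cells. Then the adversary can force a ratio of at least $s/M\ge z^{7/8}/\varepsilon$.*

**Proof.** Let $\alpha<\beta$ be the extreme items so far. Each nonempty tree has an item at distance at least $(\beta-\alpha)/2$ from $\alpha$ or from $\beta$. For one of the two, say $\alpha$, the trees with such an item contain more than $4s$ empty cells.

Let all remaining items equal $\alpha$. At the end at most $s+M\le2s$ cells are empty, counting dummy cells. So at least $2s/M$ of these trees receive $\alpha$. Each of them has internal cost at least $(\beta-\alpha)/2=\mathrm{OPT}/2$. ∎

### Known range

Present $0$ and $1$. Then apply Proposition 3 with $I=[0,1]$, $N=n-2$ and $W=8s$.

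Outcome (b) is impossible, since the initially nonempty trees have at most $2M\le\eta N$ cells. Outcome (a) forces cost at least $z^{7/8}/\varepsilon$ by Lemma 4. Outcome (c) gives cost at least $c(n-2)H^2/(8s)$. In both cases the ratio is $\Omega(\varepsilon^{-1}\log^2z)$.

### Unknown range

The adversary now runs $\Theta(\log z)$ phases of geometrically growing length. If some phase leaves too many empty cells, it moves to larger values, which makes those cells expensive to reuse. Enlarging the range for this purpose also appears in [6].

Let $\Gamma=\lceil320\gamma/\eta\rceil$, and for $0\le k<K$ put
$$N_k=\Gamma^k\lceil n/\sqrt z\,\rceil,\qquad W_k=80\varepsilon N_k,$$
where $K$ is maximal with $N_{K-1}\le n/8$. Then $K=\Theta(\log z)$. Also $\varepsilon N_0\ge\sqrt n$, so $M^2\le W_k\le AN_k$.

Suppose, for a contradiction, that some algorithm has ratio at most
$$R=\frac{cKH^2}{250\,\varepsilon}=\Theta(\varepsilon^{-1}\log^3z).$$
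Its cost on every prefix is at most $R$ times the range of that prefix, because a prefix can be completed by repeating an item.

Since $1/\varepsilon=\sqrt{n/z}$, we have $RM=O(\sqrt n\,z^{-3/8}\log^3z)$. So for large $z_0$,
$$3RM\le\min\{\eta N_0/2,\ W_0/2\}. \tag{13}$$

Present $0$ and $1$, and then play rounds $i=1,2,\dots$. Round $i$ uses the interval $I_i=[2\cdot3^{i-1},3^i]$. It applies Proposition 3 with $(N_k,W_k)$ for $k=0,1,\dots,K-1$, and ends at the first phase with outcome (a). A round has at most $n/4$ items. Start new rounds until the rounds together contain at least $n/2$ items. This uses at most $2+3n/4\le n$ items.

*Old trees receive few items.* Call a tree *old* in round $i$ if it was nonempty before that round. It contains an item that is at most $3^{i-1}$. If it receives an item in round $i$, its internal cost becomes at least $3^{i-1}$. The total cost during the round is at most $3^iR$, so this happens to at most $3R$ old trees. Hence old trees receive at most $3RM$ items in the round.

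*Outcome (b) never occurs.* Consider phase $k$. The earlier phases of the round did not end with (a). So the trees they opened have at most
$$\sum_{l<k}W_l\le160\gamma N_k/\Gamma\le\eta N_k/2$$
empty cells. By (13), old trees receive at most $\eta N_k/2$ further items.

*Every round ends with outcome (a).* Otherwise all $K$ phases have outcome (c). Different phases have disjoint sets of new trees, so their internal costs add. The cost is then at least $Kc\,3^{i-1}H^2/(80\varepsilon)>3^iR$, which is impossible.

*Empty cells accumulate.* A round ending in phase $k$ has at most $2N_k$ items. By (13), it increases the number of empty cells in nonempty trees by at least
$$W_k-3RM\ge40\varepsilon N_k.$$
This is at least $20\varepsilon$ per item of the round. After the last round, the nonempty trees therefore contain at least $10s$ empty cells.

Lemma 4 now forces a ratio of at least $z^{7/8}/\varepsilon$, which exceeds $R$ for large $z_0$. This contradiction proves the bound $\Omega(\varepsilon^{-1}\log^3z)$.

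The line is a metric space, so both lower bounds also hold for online metric TSP.

## 6. Matching algorithms

We work in an arbitrary metric space. We may assume $s\le n$, by ignoring surplus cells. If $z=s^2/n$ is bounded by a constant, we use Bertram's deterministic algorithm [7, Theorem 1]. It is $O(\sqrt n)$-competitive in every metric, uses exactly $n$ cells, and does not need $\mathrm{OPT}$. So assume that $z$ is large.

We combine the buffers of [2, 7], the doubling of [5], and the following form of the trees of [1, 6].

**Lemma 5** (after [1, 6]). *Let $L\ge\mathrm{OPT}$ and integers $Q\ge1$, $h\ge0$ be given. Points can be placed online into trees of $2^h$ cells, opened on demand, so that:*

1. *the opened trees always contain at most $Qh2^h$ empty cells;*
2. *each tree has internal cost at most $2hL/Q$, and its points are within $L/Q$ of its first point.*

**Proof.** Use binary trees, and label each node by the first point placed below it. A node is *partial* if exactly one of its children is labelled. A partial node of height $i$ *accepts* the points within $\rho_i=2^{i-h-1}L/Q$ of its label. Place each point below the unlabelled child of a lowest accepting node. If no node accepts it, open a new tree.

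Suppose two nodes of height $i$ are both partial. The earlier one was already partial when the later one was labelled, so it did not accept the later label. Hence the labels of the partial nodes of height $i$ are more than $\rho_i$ apart. They lie on a path of length at most $L$, so there are at most $Q2^{h-i+1}$ of them. Every empty cell lies below the unlabelled child of a partial node, and at height $i$ this child has $2^{i-1}$ cells. Summing over $i$ proves the first claim.

The label of a node of height $i$ is within $\rho_i$ of its children's labels. It is therefore within $2\rho_i$ of all points below it. Each node is the lowest common ancestor of at most one consecutive pair of points. So height $i$ contributes at most $2^{h-i}\cdot4\rho_i=2L/Q$ to the internal cost. ∎

Let $H$ now be maximal with $(H+1)2^H\le z/200$. Then $H=\Theta(\log z)$ and $2^H=\Theta(z/H)$. A cell is *free* if it has not been allocated to a tree.

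**Rounds.** Suppose a round starts with $a$ free cells. Put $Q=\lceil\sqrt{a/z}\rceil$. Split the free cells, in array order, into $4Q$ *buffers* whose sizes differ by at most one.

**Stages.** A round consists of stages. Each stage runs a fresh instance of Lemma 5 with some $L$ and some height $h\le H$.

- If $\mathrm{OPT}$ is known, a round has a single stage, with $L=\mathrm{OPT}$ and $h=H$.
- Otherwise, let $L$ be the optimum of the points seen so far, including the current one, rounded up to an integer power of two. It is $0$ while that optimum is $0$. Start a stage of height $0$ whenever a round starts or $L$ changes. A stage of height $h<H$ that has received $\lceil a2^{h-H}\rceil$ points is followed by one of height $h+1$.

**Allocating trees.** Each stage keeps its own set of *centres*. When it needs a tree for a point $x$, it picks a centre within $L/Q$ of $x$, making $x$ a centre if there is none. Centres are more than $L/Q$ apart, so there are at most $Q$ of them.

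Each centre holds at most one buffer, and the tree takes the leftmost $2^h$ free cells of that buffer. If the centre has no buffer with enough room, it switches to an unheld buffer with enough room. If there is none, the round ends and $x$ is passed to the next round. All buffers are released when a stage ends.

**Space.** We show by induction that every round starts with $a\ge s/2$. Suppose this holds for the current round. Since $s\ge z$, we get $Q\le3\sqrt{a/z}\le5a/z$, and hence $Q2^H\le a/40$.

When the round ends for lack of room, the number of free cells is at most
$$Q\lceil a/(4Q)\rceil+4Q2^H\le a/2.$$
So $a$ at least halves from each round to the next.

The trees of a round contain at most $2QH2^H$ empty cells. For known $\mathrm{OPT}$ this follows directly from Lemma 5. Otherwise, a stage of height $0$ leaves no empty cell. A stage of height $h\ge1$ leaves at most $QH2^h$, and its predecessor received at least $a2^{h-1-H}$ of the round's at most $a$ points. Summing over stages gives the bound.

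Now $2QH2^H\le0.03\sqrt{az}$, and initially $a\le2n$. Summing over the rounds so far, the trees contain fewer than $\sqrt{nz}/2=s/2$ empty cells. So at least $s/2$ cells are free, which completes the induction. Since $a$ halves but stays at least $s/2$, there are finitely many rounds and every point is placed.

**Cost.** By Lemma 5, a stage opens at most $a2^{-H}+1+QH=O(Q^2H)$ trees. Each has internal cost at most $2HL/Q$. Consecutive trees of the same centre in a buffer are joined at cost at most $4L/Q$.

Each buffer is taken at most once per stage. When it is taken, the link to its earlier contents costs at most $L$. So a stage costs $O(QH^2L)$ inside the buffers.

If $\mathrm{OPT}$ is unknown, a round has at most $H+1$ stages for each value of $L$, and the distinct values of $L$ sum to at most $4\,\mathrm{OPT}$. In both models, the links between buffers cost at most $4Q\cdot\mathrm{OPT}$. So the points of one round, taken alone, cost $O(QH^p\,\mathrm{OPT})$, with $p$ as in the theorem.

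Later rounds use only the free suffixes of the $4Q$ buffers. Interleaving their points with those of the current round therefore adds at most $8Q\cdot\mathrm{OPT}$.

Finally, the values of $Q$ over all rounds sum to $O(\sqrt{n/z})=O(n/s)$. The total cost is $O\big((n/s)\log^pz\big)\cdot\mathrm{OPT}$. This completes the proof of the theorem. ∎
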